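\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\I}{\mathbb I}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FPdim}{FPdim}

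\begin{document}

\title{On good reduction for Hopf algebras and fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that lifting from characteristic $p$ to characteristic zero is an equivalence from the 2-category of separable (braided, symmetric) fusion categories to that of (braided, symmetric) fusion categories of global dimension coprime to $p$, and similarly for semisimple cosemisimple Hopf algebras. This strengthens Etingof's theorems on faithfulness of the lifting and answers both questions with which his paper ends. The method also applies at primes dividing the dimension. It shows that $\dim(\C)^2/|X|^2$ is an algebraic integer for every simple object $X$ of a fusion category $\C$ in characteristic zero; in particular, Kaplansky's sixth conjecture holds. The starting point is the integrality of the braid group representations of ribbon fusion categories, which we prove using pluriharmonic maps to buildings.
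\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. We write $K$ for the field of fractions of the Witt ring $W(k)$, and $\overline K$ for an algebraic closure of $K$. A fusion category over $k$ is called \emph{separable} if its global dimension is nonzero. By \cite{EG} and \cite{ENO}, Section 9, semisimple cosemisimple Hopf algebras over $k$, separable fusion categories over $k$, and tensor functors between such categories lift uniquely to $W(k)$. We mark the lift by a tilde, and its extension to $\overline K$ by a hat.

Etingof \cite{E} proved that lifting is faithful: every equivalence $\widehat\C_1\to\widehat\C_2$, every isomorphism $\widehat F_1\to\widehat F_2$ of tensor functors, and every homomorphism $\widehat H_1\to\widehat H_2$ of Hopf algebras comes from characteristic $p$ (\cite{E}, Theorems 4.6, 4.9, 3.7). Two questions are left open in \cite{E}, Remark 5.6. Is every tensor functor $\widehat\C_1\to\widehat\C_2$ a lift? Is every fusion category or semisimple Hopf algebra of dimension coprime to $p$ a lift? Here \emph{coprime to $p$} means invertible in the ring of integers of $\overline K$. We answer both questions affirmatively.

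\begin{theorem}\label{main}
(i) A fusion category over $\overline K$ is equivalent to the lift of a separable fusion category over $k$ if and only if its global dimension is coprime to $p$.

(ii) If $\C_1,\C_2$ are separable multifusion categories over $k$, then every tensor functor $\widehat\C_1\to\widehat\C_2$ is isomorphic to the lift of a tensor functor $\C_1\to\C_2$.

(iii) Lifting is an equivalence from the 2-category of separable fusion categories over $k$ to the 2-category of fusion categories over $\overline K$ of global dimension coprime to $p$. The same holds for braided and for symmetric fusion categories.
\end{theorem}

\begin{theorem}\label{hopf}
Lifting is an equivalence from the category of semisimple cosemisimple Hopf algebras over $k$ to the category of semisimple Hopf algebras over $\overline K$ of dimension coprime to $p$.
\end{theorem}

We obtain Theorem \ref{main}(i) from an estimate which is valid at every prime (Theorem \ref{order}). That estimate has a second consequence. Let $|X|^2$ denote the squared norm of a simple object $X$, so that $\dim(\C)=\sum_X|X|^2$.

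\begin{theorem}\label{kap}
Let $X$ be a simple object of a fusion category $\C$ over an algebraically closed field of characteristic zero. Then $\dim(\C)^2/|X|^2$ is an algebraic integer. Thus, if $\C$ is spherical, $\dim(\C)/\dim(X)$ is an algebraic integer. In particular, the dimension of a simple module over a semisimple Hopf algebra $H$ divides $\dim H$.
\end{theorem}

The last assertion is Kaplansky's sixth conjecture \cite{Ka}. It was known, for example, for quasitriangular Hopf algebras \cite{EG2}, for weakly group-theoretical ones \cite{ENO2}, and for modules of dimension two \cite{NR}; and by \cite{KSZ}, $\dim H$ is even if some simple module has even dimension. Larson \cite{La} proved it for Hopf algebras having a Hopf order, but Hopf orders need not exist \cite{CM}. We work with orders in the category instead, and do not ask that they be compatible with a fiber functor. As for Theorem \ref{main}, part (ii) was proved in \cite{E}, Theorems 5.4 and 5.5, for functors satisfying a factorization hypothesis, and good reduction at $2$ was recently obtained for a family of Haagerup--Izumi categories in \cite{GSY}. We are not aware of earlier proofs of the general statements.

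Several of our tools have precedents. The use of harmonic maps to trees and buildings to prove integrality goes back to \cite{GS} and \cite{Si}. Godfard \cite{Go1,Go2,Go3} has studied the local systems of Section 3 by archimedean Hodge theory and Ocneanu rigidity, and has given evidence that they are of geometric origin, which would imply their integrality. Proposition \ref{git} is a relative of Seshadri's theorem \cite{Se}, which underlies \cite{E}. The proof of Proposition \ref{trace} combines skein lattices, as in \cite{Gi}, with the trace formulas for integrals of Hopf algebras in \cite{LR,Ku}. Lemma \ref{mult} adapts Berkovich's argument for minimal seminorms \cite{Be}.

Section 2 contains the background from algebraic geometry. In Section 3 we prove that braids act with integral eigenvalues. In Section 4 we use this to construct an order in the Drinfeld center, and then in the category itself, whose failure to be self-dual is bounded by the global dimension. Theorems \ref{kap} and \ref{main}(i) are deduced in Section 5. In Section 6 we treat tensor functors, by an argument independent of Sections 3 and 4, and finish the proofs of Theorems \ref{main} and \ref{hopf}. Our conventions on tensor categories are those of \cite{EGNO}.

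\section{Auxiliary results from algebraic geometry}

\subsection{Valued fields}\label{valued}

A \emph{valued field} will be a field $L$ of characteristic zero with a non-archimedean absolute value such that $|p|<1$. Its ring of integers is denoted by $\cO=\cO_L$. We call $L$ \emph{large} if it is algebraically closed and spherically complete, and $|L^\times|=\mathbb R_{>0}$. Every valued field embeds in a large one.

Over a large field, every ultrametric norm on a finite-dimensional space has an orthonormal basis. So passing to the unit ball identifies norms with \emph{lattices}, that is, finitely generated spanning $\cO$-submodules. For lattices $N'\subset N$ put $[N:N']=-\log|\det g|$, where $gN=N'$. This quantity is additive with respect to a subspace and the corresponding quotient. Hence, if $M\subset N$ is a lattice in a subspace, then
\begin{equation}\label{index}
[M:M\cap N']\le [N:N'].
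\end{equation}

We will use Robinson's theorem on model completeness of algebraically closed valued fields \cite{Ro} in the following form. \emph{If a finite system of polynomial equations $f=0$ and inequalities $|g|\le1$ over $\overline K$ has a solution in a valued extension of $\overline K$, then it has a solution in $\overline K$.}

\subsection{Pluriharmonic norms}

Let $E$ be a finite extension of $\mathbb Q_p$. In this subsection and in Section 3, varieties are complex, smooth, connected and quasi-projective, and local systems are $E$-local systems with quasi-unipotent local monodromy at infinity.

A semisimple local system $V$ on a variety $U$ carries a pluriharmonic norm of finite energy (\cite{BBT}, Theorem 10.26; the compact case is due to \cite{GS}). Locally on a dense open set this norm has an orthogonal basis of flat sections $v_i$, and the forms $\omega_i=\partial\log\|v_i\|$ are holomorphic. The symmetric functions of the $\omega_i$ extend holomorphically to $U$, do not depend on the choice of the norm, and commute with pullback. For these facts see \cite{BBT}, Section 10, and \cite{DM}, Theorems A--C. Put $s_m(V)=\sum_i\omega_i^m$, and for general $V$ put $s_m(V)=s_m(V^{\rm ss})$. Since pullback preserves semisimplicity \cite{Mo}, the results just quoted can be summarized as follows.

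\begin{theorem}\label{harm}
The differentials $s_m(V)\in H^0(U,\mathrm{Sym}^m\Omega^1_U)$, $m\ge1$, have the following properties.

(i) Locally on a dense open set, there are holomorphic $1$-forms $\omega_i$ such that $s_m(V)=\sum_i\omega_i^m$ for all $m$.

(ii) $s_m(V\oplus V')=s_m(V)+s_m(V')$.

(iii) $s_m(\varphi^*V)=\varphi^*s_m(V)$ for every morphism of varieties $\varphi$.

(iv) If all $s_m(V)$ vanish, then the monodromy of $V^{\rm ss}$ preserves a norm. Hence all monodromy eigenvalues of $V$ have absolute value $1$.
\end{theorem}

By (iii), local systems which become isomorphic on a finite \'etale cover have the same $s_m$.

\subsection{Tensors with integral contractions}

Let $L$ be a large field and $(H_\alpha)$ a possibly infinite family of finite-dimensional $L$-spaces with fixed bases. Let $G=\prod_\alpha GL(H_\alpha)$ and $L[G]=\bigotimes_\alpha L[GL(H_\alpha)]$. A \emph{tensor} is a linear map between two finite tensor products of spaces $H_\alpha$; the factors are its \emph{legs}.

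\begin{proposition}\label{git}
Let $\mathcal P$ be a set of tensors closed under tensor products and under permuting the factors of the source or the target. Suppose that $\tr(t)\in\cO$ whenever $t\in\mathcal P$ is an endomorphism. Let $A\subset L[G]$ be the $\cO$-span of $1$ and of the matrix entries of the functions $g\mapsto gtg^{-1}$, $t\in\mathcal P$. Then there are a large extension $L'$ of $L$ and a homomorphism of $L$-algebras $LA\to L'$ which maps $A$ into $\cO_{L'}$.
\end{proposition}

\begin{proof}
Let $\int$ be the invariant functional on $L[G]$ with $\int1=1$, and $v_p$ the $p$-adic valuation on $\mathbb Q$.

\begin{lemma}\label{omega}
For each $d$ there is a constant $C$ such that, on $GL(d)$, we have $v_p\bigl(\int f\det^{-n}\bigr)\ge-C\log(n+2)$ for all $f\in\mathbb Z[x_{ij}]$ and $n\ge0$.
\end{lemma}

\begin{proof}
We may assume that $f$ is a monomial $x^\nu$ of degree $dn$, as other degrees contribute zero. Let $\Omega=\det(\partial/\partial x_{ij})$. By Cayley's $\Omega$-process,
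$$
\int f\,{\det}^{-n}=\frac{\Omega^nf}{\Omega^n\det^n},\qquad \Omega^n{\det}^n=\prod_{i=0}^{d-1}\frac{(n+i)!}{i!}.
$$
The numerator is an integer multiple of $\prod_{i,j}\nu_{ij}!$. Legendre's formula gives $\frac j{p-1}-\log_p(j+1)\le v_p(j!)\le\frac j{p-1}$. So the numerator has valuation at least $\frac{dn}{p-1}-d^2\log_p(dn+1)$, and the denominator at most $\frac{dn+d^2}{p-1}$.
\end{proof}

Note that $A$ is a ring. We claim that $1\notin\varpi A$ if $|\varpi|<1$. Suppose that $1=\varpi f$ with $f\in A$. Only finitely many $\alpha$ occur in $f$. Below, $C_1,C_2,C_3$ are independent of $N$.

The function $f^N$ is an $\cO$-linear combination of $1$ and of functions $\tr(agtg^{-1})$, where $a$ is a matrix unit and $t\in\mathcal P$ has at most $C_1N$ legs. The integral of such a function is $\tr(\bar at)$, where $\bar a=\int g^{-1}ag$ is $G$-equivariant and has rational entries. By Lemma \ref{omega}, $p^r\bar a$ has entries in $\mathbb Z_{(p)}$ for some $r\le C_2\log(N+2)$. By the first fundamental theorem of invariant theory over $\mathbb Z$ (\cite{DP}), an equivariant map with entries in $\mathbb Z_{(p)}$ is a $\mathbb Z_{(p)}$-linear combination of permutations of the factors. Hence $p^r\tr(\bar at)\in\cO$. Thus
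$$
|\varpi|^{-N}=\Bigl|\int f^N\Bigr|\le(N+2)^{C_3}
$$
for all $N$, which is absurd.

So the submultiplicative seminorm $\|f\|=\inf\{|\lambda|:f\in\lambda A\}$ on $LA$ satisfies $\|1\|=1$. By \cite{Be}, Theorem 1.2.1, it dominates a nonzero multiplicative seminorm, which necessarily extends the absolute value of $L$. Take for $L'$ a large field containing the corresponding residue field.
\end{proof}

\section{Integrality of braid group representations}

Let $\A$ be a ribbon fusion category over an algebraically closed field of characteristic zero.

\begin{theorem}\label{braid}
For simple objects $Y,X_0,\dots,X_n$ of $\A$, the eigenvalues of every pure braid on $\Hom(Y,X_0\ot\cdots\ot X_n)$ are algebraic integers.
\end{theorem}

\begin{proof}
By Ocneanu rigidity (\cite{ENO}, Theorem 2.31), $\A$ has a split form over a number field. It suffices to prove integrality over each completion $E$ of that field at a finite place.

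The twist $\theta$ has finite order $e$ (\cite{EGNO}, Section 8.18). The full twist of the strands $i,\dots,j$ acts by $\theta_{X_i\ot\cdots\ot X_j}(\theta_{X_i}\ot\cdots\ot\theta_{X_j})^{-1}$, so its order divides $e$. Our representation defines a local system $V=V(Y;X_0,\dots,X_n)$ on the space of configurations $(z_0,\dots,z_n)$ of distinct points of $\mathbb C$. Up to reordering, conjugation and inversion, its local monodromies on the wonderful compactification are such full twists. So Theorem \ref{harm} applies. Because of the braiding, permuting the $X_j$ amounts to permuting the $z_j$.

Put $u_j=1/(z_j-z_0)$ for $1\le j\le n$. Then $V$ is pulled back from
$$
U_n=\{u\in\mathbb C^n:\ u_j\ne0,\ u_i\ne u_j\text{ for }i\ne j\},
$$
and $\partial/\partial z_0$ projects to the vector field $\xi=\sum_ju_j^2\,\partial/\partial u_j$. Fix $m\ge1$ and consider the holomorphic function on $U_n$
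$$
f(Y;X_0,\dots,X_n)=s_m(V)(\xi).
$$
It is zero for $n=0$. Write $N_{XY}^Z$ for the fusion coefficients.

\begin{lemma}\label{poly}
The function $f(Y;X_0,\dots,X_n)$ is a homogeneous polynomial of degree $m$, and
\begin{align*}
f(Y;X_0,\dots,X_n)|_{u_n=0}&=\sum_ZN_{ZX_n}^Y\,f(Z;X_0,\dots,X_{n-1}),\\
f(Y;X_0,\dots,X_n)|_{u_n=u_{n-1}}&=\sum_ZN_{X_{n-1}X_n}^Z\,f(Y;X_0,\dots,X_{n-2},Z)\quad(n\ge2).
\end{align*}
\end{lemma}

\begin{proof}
Dilations of $U_n$ are isotopic to the identity, so they preserve $s_m(V)$ by Theorem \ref{harm}(iii). Hence $f$ is homogeneous of degree $m$.

Let $\ell$ be $u_n$ or $u_n-u_{n-1}$. Remove from $\mathbb C^n$ all hyperplanes $u_j=0$, $u_i=u_j$ except $\ell=0$, and let $U'$ be the cover of the resulting variety defined by $w^e=\ell$. The divisor $w=0$ is a copy of $U_{n-1}$. The monodromy of $V$ around $\ell=0$ is a full twist or a ratio of two commuting full twists. So the pullback of $V$ extends to a local system $V'$ on $U'$. Since $\xi(\ell)/\ell$ is a polynomial, $\xi$ lifts to a regular vector field $\xi'$ on $U'$. This field is tangent to $U_{n-1}$ and restricts there to the field $\xi$ of $U_{n-1}$.

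The pullback of $f$ is $s_m(V')(\xi')$, which is holomorphic on $U'$. So $f$ extends across the general points of $\ell=0$, with restriction $s_m(V'|_{U_{n-1}})(\xi)$. By symmetry it extends across the general points of all the hyperplanes. By Hartogs' theorem it is entire, hence a polynomial.

The local system $V'|_{U_{n-1}}$ is the pullback of $V$ along the map which chooses $u_n$ so that $\ell$ is small and positive. For $\ell=u_n$, this map adds a distant unbraided strand, and the pullback is $\bigoplus_ZN_{ZX_n}^YV(Z;X_0,\dots,X_{n-1})$. For $\ell=u_n-u_{n-1}$, it doubles the last strand with some framing. A change of framing multiplies the monodromy by powers of the full twist of the two new strands, which commutes with doubled braids and has finite order. So on a finite \'etale cover the pullback is isomorphic to $\bigoplus_ZN_{X_{n-1}X_n}^ZV(Y;X_0,\dots,X_{n-2},Z)$. Now apply Theorem \ref{harm}(ii),(iii).
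\end{proof}

Let $\phi_X=\FPdim X$ and $\Delta=\sum_X\phi_X^2$. Summing over simple objects, put
$$
F_n=\Delta^{-n-1}\sum_{Y,X_0,\dots,X_n}\phi_Y\phi_{X_0}\cdots\phi_{X_n}\,f(Y;X_0,\dots,X_n).
$$
This is a symmetric homogeneous polynomial of degree $m$ in $u_1,\dots,u_n$. We have $\sum_{X,Y}\phi_X\phi_YN_{ZX}^Y=\Delta\phi_Z=\sum_{X,Y}\phi_X\phi_YN_{XY}^Z$. So Lemma \ref{poly} gives
$$
F_n|_{u_n=0}=F_{n-1},\qquad F_n|_{u_n=u_{n-1}}=F_{n-1}.
$$
By the first identity, $F_n=P(p_1,\dots,p_m)$, where $p_j=\sum_iu_i^j$ and the polynomial $P$ is independent of $n$ and has no constant term. By the second, repeating every variable $N$ times does not change the value. So $P(Np_1,\dots,Np_m)=F_n$ for all $N\ge1$. The left side is a polynomial in $N$, so we may put $N=0$. Thus $F_n=0$, for all $n$ and $m$.

At a general point of $U_n$, this says that $\sum_iw_i\,\omega_i(\xi)^m=0$ for all $m\ge1$. Here $\omega_i$ runs through the forms of Theorem \ref{harm}(i) for all choices of $Y,X_0,\dots,X_n$, and the $w_i$ are positive numbers independent of $m$. Collecting equal values and using the Vandermonde determinant, we get $\omega_i(\xi)=0$ for every $i$. So on the configuration space all the forms vanish on $\partial/\partial z_0$, and by symmetry on every $\partial/\partial z_j$. Hence all $s_m(V)$ vanish, and we conclude by Theorem \ref{harm}(iv).
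\end{proof}

\begin{corollary}\label{links}
The invariant of a framed link colored by simple objects of $\A$ is an algebraic integer.
\end{corollary}

\begin{proof}
By Alexander's theorem, the invariant is a root of unity times $\sum_Y\dim(Y)\tr\bigl(\beta|\Hom(Y,X_0\ot\cdots\ot X_n)\bigr)$ for a color-preserving braid $\beta$. The dimensions are algebraic integers, and a power of $\beta$ is pure.
\end{proof}

\section{Orders in fusion categories}

\subsection{The setting}

Let $\C$ be a fusion category over a large field $L$, and put $D=\dim(\C)$. Let $\B=\mathcal Z(\C)$. This category is nondegenerate of dimension $D^2$, and the forgetful functor $\B\to\C$ is surjective (\cite{EGNO}, Chapters 8 and 9). We suppress associativity constraints.

To avoid assuming a pivotal structure, let $\A$ be the pivotal extension of $\B$ (\cite{ENO}, Remark 3.1 and Proposition 5.14). It is a ribbon fusion category with a faithful braided functor $\A\to\B$. Over each simple object of $\B$ lie two simple objects $X$ and $X\ot\chi$ of $\A$, where $\chi$ lies over $\one$ and has dimension and twist $-1$. The transparent simple objects of $\A$ are $\one$ and $\chi$. We write $d_X\in\cO$ for dimensions in $\A$. (If $\C$ is spherical, the reader may take $\A=\B$ and ignore $\chi$.)

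Fix a representative of each isomorphism class of simple objects of $\A$. A \emph{word} is a formal tensor product of these representatives and their duals. It defines an object in each of $\A,\B,\C$. We write $VW$ for $V\ot W$. Fix a set $\I$ of words representing the simple objects of $\B$ and containing the empty word $\one$.

A \emph{tangle} is the morphism between words defined by a colored ribbon tangle \cite{T}, or its image in $\B$ or $\C$. Examples are the braidings $c_{V,W}$, the twists $\theta_W$, and the cups and caps
$$
\coev:\one\to WW^*,\quad \ev:W^*W\to\one,\quad \coev':\one\to W^*W,\quad \ev':WW^*\to\one.
$$
Let $\Tr(f)=\ev'(f\ot1)\coev$ and $\Tr'(f)=\ev(1\ot f)\coev'$. Since $c_{V,-}$ is a half-braiding, for every $g:\one\to W$, even in $\C$, we have
\begin{equation}\label{slide}
c_{V,W}\circ(1_V\ot g)=g\ot1_V .
\end{equation}
In particular, $c_{V,W}\circ(f\ot g)=g\ot f$ for $f:\one\to V$.

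For $f:V\to W$ in $\B$ put $\bar f=\theta_W^{-1}f\theta_V$. This operation respects composition and tensor products and fixes the morphisms of $\A$. For $P\in\I$, it acts on
$$
\Hom_\B(P,W)=\Hom_\A(P,W)\oplus\Hom_\A(P\ot\chi,W)
$$
by $+1$ on the first summand and $-1$ on the second. It follows that for $\beta\in\End_\B(W)$,
\begin{equation}\label{tr}
\Tr(\beta)=\Tr'(\beta)=\sum_{P\in\I}d_P\,\tr\bigl(x\mapsto\beta\bar x\ \big|\ \Hom_\B(P,W)\bigr).
\end{equation}
Indeed, if $\bar\beta=\beta$, this is the usual formula in $\A$, and if $\bar\beta=-\beta$, all three expressions vanish. The same formula holds with the operator $y\mapsto\bar y\beta$ on $\Hom_\B(W,P)$.

Let $\pi_W^\A$ and $\pi_W^\B$ be the projectors onto the $\one$-isotypic component of $W$ in $\A$ and in $\B$. Let $\ell_X\in\End(W)$ be the tangle in which a $0$-framed circle colored by $X$ encircles $W$. The sum of $d_X\ell_X$ over all simple objects of $\A$ is $\dim(\A)=2D^2$ times the projector onto the transparent part of $W$ (\cite{Mu}, Lemma 2.13). The objects $X$ and $X\ot\chi$ contribute equally, so
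\begin{equation}\label{kill}
D^2\pi^\B_W=\sum_{X\in\I}d_X\ell_X,\qquad 2\pi_W^\A=(1+\theta_W)\pi^\B_W .
\end{equation}

\subsection{Orders}

Let $\D$ be one of $\A,\B,\C$, and put $H_W=\Hom_\D(\one,W)$. An \emph{order} $\T$ in $\D$ is a family of ultrametric seminorms on the spaces $H_W$, for all words $W$, such that
$$
\|1_\one\|=1,\qquad \|f\ot g\|\le\|f\|\,\|g\|,\qquad \|t\circ f\|\le\|f\|\ \text{ for all tangles }t.
$$
For $f:V\to W$ put $\hat f=(f\ot1)\coev\in H_{WV^*}$ and $\|f\|=\|\hat f\|$. Both $\widehat{f\circ g}$ and $\widehat{f\ot g}$ are obtained by applying a tangle to $\hat f\ot\hat g$; for the second, use \eqref{slide}. So the seminorms are submultiplicative for composition and tensor product. Tangles have seminorm at most $1$, and bending strands is an isometry. A nonzero $f\in H_W$ has a left inverse, so the seminorms are in fact norms. Let $\T(V,W)\subset\Hom_\D(V,W)$ be the unit ball, a lattice. Extending these lattices gives an order over any large extension of $L$.

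For $f\in H_W$ define
$$
\|f\|^\vee=\max\{|b\circ f|:\ b\in\T(W,\one)\}\le\|f\|,
$$
and put
$$
\delta(\T)=\inf_{W}\ \inf_{0\ne f\in H_W}\frac{\|f\|^\vee}{\|f\|}\in[0,1].
$$
Note that $\|s\circ f\|^\vee\le\|s\|\,\|f\|^\vee$, and that decreasing the norms can only increase $\delta$. The rest of this section proves the following theorem.

\begin{theorem}\label{order}
After replacing $L$ by a large extension, $\C$ has an order $\cS$ with $\delta(\cS)\ge|D|$.
\end{theorem}

\subsection{Existence of orders}\label{exist}

Let $\D$ be $\A$ or $\B$, and write $\pi_W=\pi_W^\D$. The space $H_{W_1}\ot\cdots\ot H_{W_r}$ is the image of $\pi_{W_1}\ot\cdots\ot\pi_{W_r}$ in $H_{W_1\cdots W_r}$. So a morphism $t:W_1\cdots W_r\to W'_1\cdots W'_s$ defines, by restriction and projection, a tensor
$$
\langle t\rangle:H_{W_1}\ot\cdots\ot H_{W_r}\to H_{W'_1}\ot\cdots\ot H_{W'_s}.
$$
We have $\langle t\ot t'\rangle=\langle t\rangle\ot\langle t'\rangle$, and composing $t$ with braidings permutes the factors. If $\langle t\rangle$ is an endomorphism and $W=W_1\cdots W_r$, then by \eqref{tr}, or by the usual trace formula when $\D=\A$,
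\begin{equation}\label{contr}
\tr\langle t\rangle=\Tr\bigl(\theta_W\,t\,(\pi_{W_1}\ot\cdots\ot\pi_{W_r})\bigr).
\end{equation}

We will use the following construction twice. Let $\mathcal R$ be either the set of tangles or the set of morphisms of norm at most $1$ in some order. Fix $\gamma\in L^\times$ and a set $\mathbb W$ of words. Let $\mathcal P$ consist of the tensors $\gamma^{r+s}\langle t\rangle$ with $t\in\mathcal R$ and all $W_i,W'_j\in\mathbb W$. Suppose that the spaces $H_W$, $W\in\mathbb W$, have bases in which all tensors of $\mathcal P$ have entries in $\cO$. Identify $H_W^*$ with $\Hom(W,\one)$. For any word $V$, let $T_V\subset H_V$ be the $\cO$-span of the morphisms
$$
(1_V\ot\gamma w_1\ot\cdots\ot\gamma w_s)\circ t\circ(\gamma v_1\ot\cdots\ot\gamma v_r),
$$
where $t\in\mathcal R$, the $v_i$ are basis vectors, and the $w_j$ are dual basis vectors. These modules are stable under tangles. They are stable under tensor products, since the $w_j$ can be moved using the braiding. Also $T_\one=\cO$. So if every $T_V$ spans $H_V$, the seminorms $\inf\{|\lambda|:f\in\lambda T_V\}$ form an order. We call it the order \emph{generated} by these bases. In it, all $\gamma v_i$ and $\gamma w_j$ have norm at most $1$.

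\begin{lemma}\label{first}
After enlarging $L$, the category $\A$ has an order.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of tangles, and $\gamma^2=2D^2$. Let $\mathbb W$ consist of the words $XYZ^*$, with $X,Y,Z$ among our simple objects, so that $H_{XYZ^*}=\Hom(Z,X\ot Y)$. By \eqref{contr}, \eqref{kill} and Corollary \ref{links}, the set $\mathcal P$ satisfies the hypothesis of Proposition \ref{git}.

The group $G$ of that proposition is now the group of gauge transformations. It acts on the affine space of tuples $(F,F',R,R')$, where $F,R$ stand for the matrices of an associator and a braiding, and $F',R'$ for their inverses. Let $\mathbb O$ be the orbit of $\A$.

This orbit is closed, by the argument of \cite{E}, Lemma 4.2. Namely, a point of its closure satisfies the pentagon and hexagon axioms. It is rigid, because the product of the entries of $F$ and $F'$ which govern the duality of $X$ is gauge invariant and nonzero. So it is a braided fusion category. By Ocneanu rigidity (\cite{ENO}, Theorems 2.27 and 2.31), its stabilizer is a finite extension of the torus of coboundaries, which depends only on the fusion rules. Thus all orbits in the closure have the same dimension, and $\mathbb O$ is closed.

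An element of the stabilizer of $\A$ is a braided autoequivalence which is the identity on objects. It preserves the twist, hence the values of closed ribbon graphs, hence all the tensors $\langle t\rangle$. So $LA\subset L[\mathbb O]$. Conversely, the entries of $F,F',R,R'$ are, up to constant factors, values of tetrahedral and theta graphs, so they lie in $LA$. They generate $L[\mathbb O]$, since $\mathbb O$ is closed. Thus $LA=L[\mathbb O]$.

Proposition \ref{git} now gives a point of $\mathbb O(L')$, which lifts to $G(L')$. That is, over $L'$ there are bases in which $\mathcal P$ is integral. Every morphism of $\A$ is a linear combination of ribbon graphs with trivalent coupons. So these bases generate an order.
\end{proof}

\begin{lemma}\label{extend}
Let $\D\to\D'$ be $\A\to\B$ or $\B\to\C$. Every order $\T$ in $\D$ extends to an order $\T'$ in $\D'$. In the second case, if $\delta(\T)>0$, we may arrange that $\delta(\T')>0$.
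\end{lemma}

\begin{proof}
Represent the simple objects $Z$ of $\D$ by words, and choose a basis of each space $\Hom_{\D'}(\one,Z)$. List all these vectors as $x_i:\one\to Z_i$, with $x_0=1_\one$. Every $f\in\Hom_{\D'}(\one,W)$ is uniquely $\sum_if_ix_i$ with $f_i\in\Hom_\D(Z_i,W)$. Put $\|f\|=\max_i\|f_i\|$. Write $x_i\ot x_j=\sum_l\mu_{ij}^lx_l$. After multiplying all $x_i$, $i\ne0$, by a sufficiently small scalar, we have $\|\mu_{ij}^l\|\le1$ for all $i,j,l$. Then we have an order.

Let $y_i:Z_i\to\one$ be the dual basis vectors. Given $f$, choose $i$ with $\|f_i\|=\|f\|$. There is $g\in\T(W,Z_i)$ with $|\Tr(gf_i)|\ge\delta(\T)\|f\|$. The scalar $gf_i$ equals $y_igf$, and $\Tr(gf_i)$ is this scalar times $d_{Z_i}\in\cO$. Hence $\delta(\T')\ge\delta(\T)/\max_i\|y_i\|$.
\end{proof}

Thus, after enlarging $L$, the category $\B$ has an order.

\subsection{A trace formula in the center}

In this subsection all morphisms are taken in $\B$. By \eqref{kill}, $\|\pi_W\|\le|D|^{-2}$ in any order. The next proposition replaces $D^2$ by $D$.

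\begin{proposition}\label{trace}
Let $\T$ be an order in $\B$, let $W=W_1\cdots W_m$, and let $a\in\T(\one,W)$, $b\in\T(W,\one)$. Put $z=b\,(\pi_{W_1}\ot\cdots\ot\pi_{W_m})\,a$. Then $D^mz\in\cO$.
\end{proposition}

\begin{proof}
We will express $D^{2m}z^2$ through traces of operators with integral eigenvalues. For $P,Q\in\I$ put
$$
\mathcal N_{P,Q}=\bigoplus_{\mathbf X}\Hom(\mathbf X,Q)\ot\Hom(P,\mathbf X),\qquad \mathbf X=X_1\cdots X_m,\ X_j\in\I .
$$
Given words $U_1,\dots,U_m$ with product $\mathbf U$, and morphisms $x:P\to\mathbf U$, $y:\mathbf U\to Q$, define
$$
[y,x]=\sum_{\mathbf X}\sum_{\mathbf v}y\mathbf v\ot\mathbf v^*x\in\mathcal N_{P,Q}.
$$
Here $\mathbf v=v_1\ot\cdots\ot v_m$, each $v_j$ runs through a basis of $\Hom(X_j,U_j)$, and $\mathbf v^*=v_1^*\ot\cdots\ot v_m^*$ is formed from the bases dual under composition. By semisimplicity, $\mathcal N_{P,Q}$ is the space generated by the bilinear symbols $[y,x]$ subject to the relations $[yf,x]=[y,fx]$ for $f=f_1\ot\cdots\ot f_m$. Let $\Lambda$ be the $\cO$-span of all $[y,x]$ with $\|x\|,\|y\|\le1$ and arbitrary $U_j$. It spans $\mathcal N_{P,Q}$.

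\emph{The module $\Lambda$ is bounded.} Fix $\mathbf X$, $y':Q\to\mathbf X$ and $x':\mathbf X\to P$. It suffices to bound
$$
\sum_{\mathbf v}\Tr(y\mathbf vy')\Tr(x'\mathbf v^*x)
$$
independently of $\mathbf U$, $x$ and $y$. Bend $v_j$ to $\hat v_j:\one\to U_jX_j^*$, and $v_j^*$ to $\check v_j:U_jX_j^*\to\one$. Then $\sum_{v_j}\hat v_j\check v_j=d_{X_j}\pi_{U_jX_j^*}$. By naturality of the braiding, the two traces have the forms $\varphi\circ(\bigotimes_j\hat v_j)$ and $(\bigotimes_j\check v_j)\circ\varphi'$, where $\varphi,\varphi'$ do not depend on $\mathbf v$, and $\|\varphi\|\le\|y'\|$, $\|\varphi'\|\le\|x'\|$. So the sum is at most $|D|^{-2m}\|x'\|\,\|y'\|$ in absolute value.

\emph{The operator.} Let $\sigma:\mathbf UW\to(U_1W_1)\cdots(U_mW_m)$ be the shuffle braid in which the $W_j$ pass over the $U_i$. Put
$$
\eta_{\mathbf U}=(1_{\mathbf U}\ot b)\,\sigma^{-1}\Bigl(\bigotimes_jc_{W_j,U_j}c_{U_j,W_j}\Bigr)\,\sigma\,(1_{\mathbf U}\ot a)\in\T(\mathbf U,\mathbf U).
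$$
Both $\sigma$ and $\eta$ are natural in each $U_j$. Closing up the strands of $\eta_{\mathbf X}$ produces unlinked meridians around the $W_j$, so $\Tr(\eta_{\mathbf X})=b(\bigotimes_j\ell_{X_j})a$. By \eqref{kill},
\begin{equation}\label{eta}
\sum_{\mathbf X}d_{X_1}\cdots d_{X_m}\Tr(\eta_{\mathbf X})=D^{2m}z .
\end{equation}
Define an operator on $\mathcal N_{P,Q}$ by
$$
\Phi[y,x]=\bigl[(\bar y\,\eta_{\mathbf U}\ot b)\,\sigma^{-1},\ \sigma\,(\bar x\ot a)\bigr],
$$
where the symbol on the right is taken for the words $U_jW_j$. It is well defined by naturality, and it preserves $\Lambda$. Since $\Lambda$ is bounded and spans, the eigenvalues of $\Phi$ lie in $\cO$. Hence
$$
\tau:=\sum_{P,Q\in\I}d_Pd_Q\tr(\Phi|\mathcal N_{P,Q})\in\cO .
$$

\emph{The trace.} The diagonal block of $\Phi$ at $\mathbf X$ is $y\ot x\mapsto\sum_{\mathbf v}\bar y\alpha_{\mathbf v}\ot\beta_{\mathbf v}\bar x$, where now $v_j$ runs through a basis of $\Hom(X_j,X_jW_j)$ and
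$$
\alpha_{\mathbf v}=\eta_{\mathbf X}(1\ot b)\sigma^{-1}\mathbf v,\qquad \beta_{\mathbf v}=\mathbf v^*\sigma(1\ot a).
$$
By \eqref{tr}, $\tau=\sum_{\mathbf X}\sum_{\mathbf v}\Tr(\alpha_{\mathbf v})\Tr'(\beta_{\mathbf v})$. Close the strands $X_1,X_2,\dots$ of $\beta_{\mathbf v}$ on the left, one at a time. Naturality of the braiding gives
$$
\Tr'(\beta_{\mathbf v})=(\epsilon_1\ot\cdots\ot\epsilon_m)\circ a,
$$
where $\epsilon_j:W_j\to\one$ is the left partial closure of $v_j^*$ over $X_j$.

Choose the bases compatibly with decompositions of the $W_j$ into simple objects. Then $\epsilon_j=0$ if $v_j$ belongs to a summand other than $\one$. The remaining basis vectors are $v_j=1_{X_j}\ot w_j$, with $w_j$ running through a basis of $H_{W_j}$. For them $\epsilon_j=d_{X_j}w_j^*$ and $\alpha_{\mathbf v}=\bigl(b\circ\bigotimes_jw_j\bigr)\,\eta_{\mathbf X}$. Since $\sum_{w_j}w_jw_j^*=\pi_{W_j}$, we get from \eqref{eta}
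$$
\tau=z\sum_{\mathbf X}d_{X_1}\cdots d_{X_m}\Tr(\eta_{\mathbf X})=D^{2m}z^2 .\qedhere
$$
\end{proof}

\begin{corollary}\label{center}
After enlarging $L$, the category $\B$ has an order $\T$ with $\delta(\T)\ge|D|$.
\end{corollary}

\begin{proof}
Start with any order in $\B$. Let $t$ be an endomorphism of $W=W_1\cdots W_r$ with $\|t\|\le1$. By \eqref{contr},
$$
\tr\langle t\rangle=\ev'(\theta_Wt\ot1)\,(\pi_{W_1}\ot\cdots\ot\pi_{W_r}\ot\pi_{W^*})\,\coev .
$$
So $|\tr\langle t\rangle|\le|D|^{-r-1}$ by Proposition \ref{trace}. Applying this to $t^{\ot N}$ and letting $N\to\infty$, we get $|\tr\langle t\rangle|\le|D|^{-r}$.

In the construction of Subsection \ref{exist}, take for $\mathcal R$ the morphisms of norm at most $1$, for $\mathbb W$ the set of all words, and $\gamma^2=D$. We have just checked the hypothesis of Proposition \ref{git}. Since $\mathcal P$ contains spanning sets of all $H_W$ and $H_W^*$, we have $LA=L[G]$. So over some $L'$ there are bases in which $\mathcal P$ is integral. Let $\T$ be the order they generate. If $f=\sum\lambda_iv_i$ is the expansion of $f\in H_W$ in such a basis, then
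$$
\|f\|\le|\gamma|^{-1}\max_i|\lambda_i|,\qquad \|f\|^\vee\ge|\gamma|\max_i|\lambda_i| .\qedhere
$$
\end{proof}

\subsection{From the center to the category}

Fix $\T$ as in Corollary \ref{center}, and extend it to $\C$ by Lemma \ref{extend}. The pointwise infimum of a chain of orders is an order. So by Zorn's lemma there is an order $\cS$ in $\C$ whose norms are at most those of this extension and cannot be decreased further. Put $\delta=\delta(\cS)$. Then $\delta>0$, and $\T(V,W)\subset\cS(V,W)$ for all words $V,W$. From now on $H_W=\Hom_\C(\one,W)$, and unlabelled norms refer to $\cS$.

\begin{lemma}\label{mult}
For $f\in H_V$ and $a\in H_W$ we have $\|f\ot a\|=\|f\|\,\|a\|$.
\end{lemma}

\begin{proof}
By \eqref{slide}, reordering the factors of a tensor product of vectors does not change its norm. It follows, as for the spectral seminorm of a commutative ring, that $f\mapsto\lim_n\|f^{\ot n}\|^{1/n}$ is an order. It is at most $\|\cdot\|$, hence equal to it. So $\|f^{\ot n}\|=\|f\|^n$.

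Now let $\|a\|=1$. Then $\|f\|'=\lim_n\|f\ot a^{\ot n}\|$ is a decreasing limit, and $\|1_\one\|'=1$. Reordering again, we see that $\|\cdot\|'$ is an order. Hence $\|f\|=\|f\|'\le\|f\ot a\|\le\|f\|$.
\end{proof}

Fix $0<r<1$. Choose a word $W$ and $a\in H_W$ with $\|a\|=1$ and $\|a\|^\vee\le\delta/r$.

\begin{lemma}\label{h}
There is $h\in\cS(W,W)$ such that $ha=\lambda a$ with $|\lambda|=r$, and
$$
\|(1_U\ot h\ot1_{U'})\,x\|^\vee\le\delta/r
$$
for all words $U,U'$ and all $x\in\cS(\one,UWU')$.
\end{lemma}

\begin{proof}
The set $M=\{g\circ(a\ot a):g\in\cS(WW,W)\}$ is a lattice in $H_W$. Let $b:W\to\one$ satisfy $bM\subset\cO$. Write $b=\ev(\hat b\ot1_W)$ with $\hat b\in H_{W^*}$. Every element of $\cS(W^*WW,\one)$ has the form $\ev(1\ot g)$ with $g\in\cS(WW,W)$. Hence $\|\hat b\ot a\ot a\|^\vee\le1$. By Lemma \ref{mult} and the definition of $\delta$,
$$
\|b\|=\|\hat b\ot a\ot a\|\le1/\delta .
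$$
Therefore $|ba|\le\|b\|\,\|a\|^\vee\le1/r$. By duality for lattices, $\lambda a\in M$ when $|\lambda|=r$. Write $\lambda a=g(a\ot a)$ and put $h=g\circ(a\ot1_W)$. Then $ha=\lambda a$. By \eqref{slide}, the vector $(1\ot h\ot1)x$ has the form $s\circ a$ with $\|s\|\le1$, which gives the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
We show that $\delta\ge\delta(\T)$. The idea is that in a high tensor power of $W$ almost every vector nearly attains the infimum $\delta$, while the vectors coming from $\B$ form a subspace of positive proportion.

Let $W_-\subset W$ be the sum in $\C$ of the generalized eigenobjects of $h$ with eigenvalues of absolute value less than $r$. It is a proper subobject, so $\rho=\FPdim W_-/\FPdim W<1$. Put $C=\sum_{Z\in\I}\FPdim Z$. For each $n$, some $Z\in\I$ occurs in the object $W^{\ot n}$ of $\B$ with multiplicity $\mu\ge(\FPdim W)^n/C$. Put $V=W^{\ot n}Z^*$. Since $\B\to\C$ preserves Frobenius--Perron dimensions,
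\begin{gather*}
\dim\Hom_\B(\one,V)=\mu,\qquad \dim H_V\le C^2\mu,\\
\dim\Hom_\C(\one,W_-^{\ot n}\ot Z^*)\le C^2\rho^n\mu .
\end{gather*}

Consider the lattices $N=\cS(\one,V)$ and $N'=\{x\in N:\|x\|^\vee\le\delta/r\}$ in $H_V$. Let $h_j$ be the operator on $H_V$ given by $h$ in the $j$-th factor. The $h_j$ commute, and map $N$ into $N'$ by Lemma \ref{h}. Multiplication by a scalar $\kappa$ with $|\kappa|=\delta$ also maps $N$ into $N'$. Since the residue field is infinite, we can choose $t_j\in\cO$ such that
$$
\Bigl|\kappa+\sum_jt_j\lambda_j\Bigr|=\max(\delta,|\lambda_1|,\dots,|\lambda_n|)
$$
for each joint eigenvalue $(\lambda_1,\dots,\lambda_n)$ of the $h_j$. This maximum is at least $r$, except for the joint eigenvalues occurring in $\Hom_\C(\one,W_-^{\ot n}\ot Z^*)$. Taking the determinant of $\kappa+\sum t_jh_j$, we get
$$
[N:N']\le C^2\mu\bigl(\log(1/r)+\rho^n\log(1/\delta)\bigr).
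$$

On the other hand, $M=\T(\one,V)\subset N$ has rank $\mu$. For $x\in M\cap N'$ we have
$$
\delta(\T)\|x\|_\T\le\|x\|_\T^\vee\le\|x\|^\vee\le\delta/r .
$$
So $[M:M\cap N']\ge\mu\log(r\delta(\T)/\delta)$. By \eqref{index},
$$
\log\bigl(r\delta(\T)/\delta\bigr)\le C^2\bigl(\log(1/r)+\rho^n\log(1/\delta)\bigr).
$$
Let $n\to\infty$, and then $r\to1$. As $C$ depends only on $\B$, we obtain $\delta\ge\delta(\T)\ge|D|$.
\end{proof}

\section{Divisibility and good reduction}

\subsection{Divisibility of dimensions}\label{div}

Let $\cS$ be as in Theorem \ref{order}. Let $W$ be a finite direct sum of words, and let $\Gamma\subset\End_\C(W)$ be the ring of matrices with entries in $\cS$. After bending strands, the inequality $\delta(\cS)\ge|D|$ gives
\begin{equation}\label{dual}
\Tr(\Gamma q)\subset\cO\ \text{ or }\ \Tr'(\Gamma q)\subset\cO\quad\Longrightarrow\quad Dq\in\Gamma .
\end{equation}

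Write $W=\bigoplus_XX\ot M_X$, the sum being over the simple objects of $\C$, and let $e_X$ be the isotypic projectors. Fix isomorphisms $a_X:X\to X^{**}$. The pivotal structure of $\A$ gives an isomorphism $W\to W^{**}$, which in $\C$ has the form $\bigoplus_Xa_X\ot Q_X$ with $Q_X\in GL(M_X)$. So for $f=(f_X)\in\End_\C(W)=\prod_X\End(M_X)$,
$$
\Tr(f)=\sum_Xt_X\tr(Q_Xf_X),\qquad \Tr'(f)=\sum_Xt'_X\tr(Q_X^{-1}f_X),
$$
where $t_X$ and $t'_X$ are the traces of $a_X$ and $(a_X^{-1})^*$. By definition, $t_Xt'_X=|X|^2$.

Fix $X$ with $M_X\ne0$, and define elements of $\End(M_X)\subset\End_\C(W)$ by
$$
q=Q_X^{-1}/t_X,\qquad q'=Q_X/t'_X .
$$
For $f\in\Gamma$ we have $\Tr(fq)=\Tr'(fq')=\tr(f_X)$. This lies in $\cO$, because $\Gamma$ is a finite $\cO$-algebra. By \eqref{dual},
\begin{equation}\label{key}
Dq,\ Dq'\in\Gamma,\qquad\text{and hence}\qquad \frac{D^2}{|X|^2}\,e_X=D^2qq'\in\Gamma .
\end{equation}

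\begin{proof}[Proof of Theorem \ref{kap}]
The category is defined over $\overline{\mathbb Q}$ (\cite{ENO}, Theorem 2.31). Given a finite place of $\overline{\mathbb Q}$, extend scalars to a large field inducing it. Since $\B\to\C$ is surjective, $X$ occurs in some word. By \eqref{key}, $D^2/|X|^2$ is an eigenvalue of an element of $\Gamma$, so it is integral at the given place. This proves the first assertion. In a spherical category $|X|^2=\dim(X)^2$. Finally, if $H$ is a semisimple Hopf algebra, then the square of its antipode is the identity (\cite{LR}, \cite{EGNO}). So $\Rep H$ is spherical with the ordinary dimensions, and its global dimension is $\dim H$.
\end{proof}

\subsection{Good reduction}\label{forms}

Let $L$ be an algebraically closed valued field. An additive $\cO$-linear category is \emph{split semisimple} if each object is a finite direct sum of objects from a finite list $(X_i)$ with $\Hom(X_i,X_j)=\delta_{ij}\cO$. An \emph{integral form} of a multifusion category $\C$ over $L$ is a split semisimple rigid monoidal category $\C_\cO$ with a tensor equivalence $L\ot\C_\cO\cong\C$. Its reduction is a multifusion category over the residue field, and squared norms reduce to squared norms.

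To give an integral form is to give bases of the spaces $\Hom(X_l,X_i\ot X_j)$ in which the associativity and unit constraints, their inverses, and a choice of duality morphisms have entries in $\cO$. An integral form of a tensor functor is described in the same way. These are finite systems of conditions of the kind considered in Subsection \ref{valued}. So if such a structure over $\overline K$ has an integral form over a valued extension, it has one over $\cO_{\overline K}$. That form is then defined over the ring of integers $R$ of a finite extension of $K$.

Lifts of separable categories, and of tensor functors between them, are unique (\cite{ENO}, Theorem 9.3 and Corollary 9.4). This is a consequence of the vanishing of Davydov--Yetter cohomology, and holds over $R$ just as over $W(k)$. So an integral form with separable reduction is equivalent to the base change of the lift of that reduction, and likewise for functors.

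\begin{proof}[Proof of Theorem \ref{main}(i)]
The global dimension of a lift reduces to a nonzero element of $k$, so the condition is necessary. Conversely, let $|D|=1$. It suffices to construct an integral form over a large extension of $\overline K$, since its reduction will have nonzero global dimension.

Keep the notation of Subsection \ref{div}. By \eqref{key}, $q,q'\in\Gamma$. As $|X|^2$ is an algebraic integer, also $e_X=|X|^2qq'\in\Gamma$. So $\Gamma=\prod_X\Gamma_X$ with $\Gamma_X\subset\End(M_X)$. Suppose that $g\in\End(M_X)$ and $\tr(\Gamma_Xg)\subset\cO$. Then $\Tr(\Gamma gq)\subset\cO$, so $gq\in\Gamma$ by \eqref{dual}, and $g=|X|^2gqq'\in\Gamma$. Now $\Gamma_X$ preserves some lattice $N\subset M_X$, and every $g\in\End_\cO(N)$ satisfies $\tr(\Gamma_Xg)\subset\cO$. Therefore $\Gamma_X=\End_\cO(N)$.

Thus the endomorphism ring in $\cS$ of any direct sum of words is a product of matrix algebras over $\cO$. Hence the additive idempotent completion of $\cS$ is split semisimple. It is rigid monoidal, and its generic fiber is $\C$, because every simple object of $\C$ occurs in a word.
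\end{proof}

\section{Descent of tensor functors}

\subsection{Module categories}

We use the following theorem of Coulembier, Stroi\'nski and Zorman (\cite{CSZ}, Theorem 7.1): an algebra in a finite tensor category is exact if and only if it has no nonzero nilpotent ideals. In a fusion category, exactness means that the category of modules is semisimple.

\begin{proposition}\label{module}
Let $\E_\cO$ be an integral form of a multifusion category $\E$ over a large field $L$. Every finite semisimple $\E$-module category $\M$ is the generic fiber of a split semisimple $\E_\cO$-module category.
\end{proposition}

\begin{proof}
We may assume that $\M$ is indecomposable. Then $\M$ is the category of right modules in $\E$ over the internal endomorphism algebra $A$ of a simple object. This algebra lies in one of the diagonal fusion components of $\E$. By a lattice in $A$ we mean a choice of lattices in the spaces $\Hom(X_i,A)$; it is an object of $\E_\cO$. Call it a \emph{suborder} if it contains the unit and is closed under multiplication. Suborders exist: add the unit to a sufficiently small multiple of any lattice.

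Let $Y=\bigoplus_iX_i$. For a suborder $A'$, put
$$
\Gamma(A')=\End_{A'}(Y\ot A')=\Hom(Y,Y\ot A').
$$
This is a subring and a lattice in the semisimple $L$-algebra $\End_A(Y\ot A)$, and it has each $\Hom(X_i,A')$ as a direct summand. If $A''\supset A'$ is another suborder, then $\Gamma(A'')$ lies in the dual of $\Gamma(A')$ for the trace form of the regular representation, which is nondegenerate. So the infimum of the norms attached to a chain of suborders is a norm, and its unit ball is a suborder. By Zorn's lemma there is a maximal suborder $A_\cO$.

Its reduction $A_0$ has no nonzero nilpotent ideals. Otherwise it would have a nonzero ideal of square zero. Lift this ideal to a direct summand $J$ of the object $A_\cO$. For some nonzero $\varpi$ with $|\varpi|<1$,
$$
A_\cO J+JA_\cO\subset J+\varpi^2A_\cO,\qquad J^2\subset\varpi^2A_\cO .
$$
Then $A_\cO+\varpi^{-1}J$ is a strictly larger suborder, a contradiction.

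By \cite{CSZ}, every $A_0$-module in the diagonal component containing $A_0$ is projective. An $A_0$-module $M$ in another component is a direct summand of $X\ot X^*\ot M$ for a simple $X$ in that component, and $X^*\ot M$ lies in the diagonal component. So $M$ is projective too. Therefore $\Gamma(A_\cO)$ has semisimple reduction. Since $\cO$ is henselian with algebraically closed residue field, $\Gamma(A_\cO)$ is a product of matrix algebras over $\cO$. Hence the direct summands of free $A_\cO$-modules form a split semisimple $\E_\cO$-module category with generic fiber $\M$.
\end{proof}

\subsection{Tensor functors}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $F:\widehat\C_1\to\widehat\C_2$ be a tensor functor. Extend scalars to a large field, and put $\C_{i,\cO}=\cO\ot\widetilde\C_i$. The functor $F$ makes $\widehat\C_2$ a module category over $\widehat\C_1\boxtimes\widehat\C_2^{\,\rm op}$. By Proposition \ref{module}, this module category is the generic fiber of a split semisimple $(\C_{1,\cO},\C_{2,\cO})$-bimodule category $\M_\cO$.

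Let $M\in\M_\cO$ be the object with generic fiber $\one$. The functor $Y\mapsto M\ot Y$ from $\C_{2,\cO}$ to $\M_\cO$ is an equivalence on generic fibers. So it induces a bijection on indecomposable objects, and is an equivalence of right module categories. The right module endofunctors of $\C_{2,\cO}$ form the monoidal category $\C_{2,\cO}$. Thus the left action defines a tensor functor $\C_{1,\cO}\to\C_{2,\cO}$ whose generic fiber is isomorphic to $F$. By Subsection \ref{forms}, $F$ has an integral form over $\cO_{\overline K}$, and is isomorphic to the lift of the reduction of that form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
By \cite{E}, Theorem 4.9, every isomorphism between lifts of tensor functors of separable fusion categories is a lift. It is the lift of a unique isomorphism, namely its reduction. Together with (i) and (ii), this proves the statement for fusion categories.

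A braiding on $\widehat\C$ makes the tensor product a tensor functor $T:\widehat\C\boxtimes\widehat\C\to\widehat\C$, with isomorphisms of tensor functors $T(X\boxtimes\one)\cong X\cong T(\one\boxtimes X)$. Through these isomorphisms, the braiding is the composite
$$
T(X\boxtimes\one)\ot T(\one\boxtimes Y)\cong T(X\boxtimes Y)\cong T(\one\boxtimes Y)\ot T(X\boxtimes\one).
$$
By what we have proved, $T$ and the two isomorphisms may be taken to be lifts. So the braiding is defined over $W(k)$, and it is the lift of its reduction. Finally, the identities expressing that a braiding is symmetric, or that a tensor functor is braided, hold over $W(k)$ if they hold over $\overline K$. They then hold over $k$.
\end{proof}

Taking $\C_1=\Rep H$ and $\C_2=\mathrm{Vec}_k$ in Theorem \ref{main}(ii), we obtain the special case singled out in \cite{E}, Remark 5.6.

\begin{corollary}
If $H$ is a semisimple cosemisimple Hopf algebra over $k$, then every Drinfeld twist for $\widehat H$ is gauge equivalent to a lift of a twist for $H$.
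\end{corollary}

\subsection{Hopf algebras}

\begin{proof}[Proof of Theorem \ref{hopf}]
Semisimple cosemisimple Hopf algebras over $k$ have dimension coprime to $p$ (\cite{EG}, \cite{LR}), and lifting is fully faithful by \cite{E}, Theorem 3.7. Let $H$ be a semisimple Hopf algebra over $\overline K$ of dimension coprime to $p$. By Theorem \ref{main}, $\Rep H\cong\widehat\C$ for a separable $\C$, and the forgetful functor is isomorphic to the lift of a fiber functor $F$ on $\C$. Then $\End(\widetilde F)$ is a Hopf algebra, free over $W(k)$, with geometric generic fiber $H$ and reduction $H_0=\End(F)$.

The antipode $S$ of $H$ is an involution, hence so is that of $H_0$. Thus $\tr(S^2|H_0)=\dim H\ne0$ in $k$, and $H_0$ is semisimple and cosemisimple by \cite{LR}. By uniqueness of the lift (\cite{EG}, Theorem 2.1), $H\cong\widehat H_0$.
\end{proof}

\begin{remark}
The bound in Theorem \ref{order} is optimal. Indeed, the proof of \eqref{key} shows that every order in a spherical category satisfies $\delta\le|\dim X|$ for all simple $X$. For $\C=\Rep SL_2(\mathbb F_p)$ and the Steinberg representation $X$, this reads $\delta\le|D|$.
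\end{remark}

\begin{remark}
Theorem \ref{kap} concerns categorical dimensions. It implies that $\FPdim(\C)/\FPdim(X)$ is an algebraic integer when $\C$ is pseudo-unitary, in particular when $\FPdim(\C)$ is an integer. We do not prove this for arbitrary fusion categories, for which the question is raised in \cite{ENO2}.
\end{remark}

\end{document}
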